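\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,total={5.8in,7.8in}]{geometry}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{teo}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newcommand{\tM}{\tilde{M}}

\title{Compact manifolds without conjugate points and with a contracting axis have topologically mixing geodesic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that the geodesic flow of a compact manifold without conjugate points, of any dimension, is topologically transitive if the fundamental group is acylindrically hyperbolic. If the universal covering has a contracting axis, for instance if the fundamental group is Gromov hyperbolic, then the flow is topologically mixing and every horospherical leaf is dense. These are the theorems of Eberlein and Ballmann with no assumption of visibility, divergence or curvature. The main tool holds on every compact manifold without conjugate points: Green's theorem on the divergence of geodesic rays is true in all dimensions almost everywhere, for every invariant measure.
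\end{abstract}

\section{Introduction}
The dynamics of geodesic flows without conjugate points is built on Eberlein's work of 1972 and 1973 \cite{eber72,eber73}. He proved that the flow of a compact manifold is topologically mixing, and that its horospherical leaves are dense, provided the universal covering satisfies the visibility axiom. Behind this axiom lies the \emph{divergence of geodesic rays}: two distinct rays with the same origin in the universal covering should move infinitely far apart. Green proved divergence for surfaces in 1954 \cite{green54}. Whether it holds for all compact manifolds is a long-standing question \cite{burns21,knie25}. When the fundamental group is Gromov hyperbolic, Ruggiero showed that divergence and visibility are equivalent (see Section 2 of \cite{knie25}). Accordingly, recent work either stays in dimension two, like Mamani's construction of mixing expansive factors \cite{mam23}, or takes one of the two properties as a hypothesis \cite{clim21,mamrug23,wu24,knie25}. In non-positive curvature, where divergence is automatic, Ballmann replaced visibility by the existence of one axis of rank one \cite{ball82}. Our main result needs none of these assumptions.

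\begin{teo}\label{main}
Let $M$ be a compact manifold without conjugate points of dimension $n\geq 2$ and $\phi_t$ be its geodesic flow.
\begin{enumerate}
\item If $\pi_1(M)$ has a Morse element, then $\phi_t$ is topologically transitive.
\item If the universal covering $\tM$ has a contracting axis, then $\phi_t$ is topologically mixing and every stable or unstable horospherical leaf is dense in $T_1M$.
\end{enumerate}
\end{teo}

The definitions are recalled in Subsection \ref{axes}. Item 1 applies to all acylindrically hyperbolic groups \cite{sisto16}. Item 2 applies to \emph{every} metric without conjugate points when $\pi_1(M)$ is Gromov hyperbolic, or more generally hyperbolic relative to proper subgroups \cite{osin06,sisto13}. It also contains the rank one case in non-positive curvature \cite{best09}. As far as we know, even transitivity was unknown for a general metric without conjugate points on a compact quotient of real hyperbolic $n$-space.

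Item 2 rests on the following form of Green's theorem, in which the fundamental group is arbitrary.

\begin{teo}\label{green}
Let $M$ be a compact manifold without conjugate points and $\mu$ be a probability measure on $T_1M$ invariant by $\phi_t$. Then $\mu$-almost every vector has the following property. If $\theta\in T_1\tM$ is a lift of it and $\epsilon>0$, then
\[ \lim_{t\to\infty}\ \inf_{\eta,s}\ d(\gamma_\theta(t),\gamma_\eta(s))=\infty, \]
where $s\geq0$ and $\eta$ ranges over the unit vectors with the same base point as $\theta$ and $\sphericalangle(\theta,\eta)\geq\epsilon$.
\end{teo}

In particular, Liouville almost every ray diverges from all other rays with the same origin. The closest earlier result that we know is due to Ruggiero, who proved that rays meeting an axis diverge from it \cite{rugg08}. We give two applications.

\begin{cor}\label{three}
Let $M$ be a compact orientable $3$-manifold without conjugate points. Then its geodesic flow is topologically transitive if and only if $M$ is not Seifert fibered.
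\end{cor}

\begin{cor}\label{generic}
Let $M$ be a compact manifold without conjugate points of dimension $n\geq2$ with Gromov hyperbolic fundamental group. Then there is a dense $G_\delta$ set of points $\xi\in\partial\tM$ such that every point of $\tM$ is joined to $\xi$ by exactly one geodesic ray.
\end{cor}

Let us describe the ideas of the proofs. If a point moves along a geodesic at unit speed, its distance to a fixed target decreases at speed at most one. The accumulated loss is a monotone function of time. By Morse's device of rounding corners \cite{morse24}, it grows whenever the geodesic does not point at the target. When the geodesic ends in a ball containing the target, the total loss is bounded, and a ball has a finite net. So a geodesic can see its final ball under a definite angle only a bounded number of times. Theorem \ref{green} then follows from the invariance of the measure. The mechanism is close in spirit to Mather's graph theorem \cite{mather91}.

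Secondly, the same monotonicity in two variables gives transitivity. It only asks that two long geodesics can be joined with a sublinear loss of length. We join them through one of two independent axes, as in the extension lemma for contracting elements \cite{yang19}.

Finally, mixing requires precise control of lengths. The classical route goes through cross ratios and the length spectrum \cite{otal92,dalbo00}, and uses that Busemann functions depend continuously on points at infinity. This is not available here. We use Theorem \ref{green} to build covering isometries across which distances add up with arbitrarily small error. A pair of crossing geodesics then produces a small positive change of length that can be repeated at will.

Section 2 collects notation and background. Theorem \ref{green} is proved in Section 3. Section 4 treats transitivity and Corollary \ref{three}. Section 5 introduces the gates of a contracting axis and proves Corollary \ref{generic}. Section 6 studies lengths of geodesic arcs, and Section 7 finishes the proof of Theorem \ref{main}.

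\section{Preliminaries}

\subsection{Compact manifolds without conjugate points}
Throughout, $M$ is a $C^\infty$ compact connected Riemannian manifold without boundary and without conjugate points. Its dimension is $n\geq2$, its diameter is $d_0$, and $\Gamma$ is the group of covering isometries of $\tM$. The exponential maps of $\tM$ are diffeomorphisms. Hence two points $x,z$ are joined by a unique geodesic segment $[x,z]$, all geodesics are minimizing, and the distance $d$ is smooth off the diagonal.

We write $S_x$ for the unit sphere of $T_x\tM$, $\gamma_\theta$ for the geodesic with initial vector $\theta$, and $B(x,r)$ for closed balls. For $z\neq x$, let $V(x,z)\in S_x$ be the initial vector of $[x,z]$. The notation $u=v\pm\epsilon$ means $|u-v|\leq\epsilon$.

The flow $\phi_t$ is topologically transitive if it has a dense orbit. It is topologically mixing if any two non-empty open sets $U,U'$ satisfy $\phi_t(U)\cap U'\neq\emptyset$ for all large $|t|$.

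\begin{lem}\label{corner}
For every $\epsilon>0$ there is $\delta>0$ such that $d(\gamma_\eta(-1),\gamma_\theta(1))\leq 2-\delta$ whenever $\theta,\eta\in S_x$ and $\sphericalangle(\theta,\eta)\geq\epsilon$.
\end{lem}
\begin{proof}
A path with a corner is not minimizing, so the distance is less than $2$. It is a continuous $\Gamma$-invariant function of $(\theta,\eta)$, and $M$ is compact.
\end{proof}

\begin{lem}\label{taylor}
There is $C_0>0$ such that, if $d(y,y')\leq1/2$ and $d(y,z)\geq1$, then
\[ d(y',z)=d(y,z)-\langle \exp_y^{-1}y',V(y,z)\rangle\pm C_0\,d(y,y')^2. \]
\end{lem}
\begin{proof}
Put $\theta=V(y,z)$. Since $\gamma_\theta$ is minimizing,
\[ 1-d(y',\gamma_\theta(-1))\leq d(y',z)-d(y,z)\leq d(y',\gamma_\theta(1))-1. \]
Both bounds are smooth functions of $y'\in B(y,1/2)$ with uniformly bounded Hessian. At $y$ they vanish and have gradient $-\theta$.
\end{proof}

\subsection{Horospherical leaves}
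The Busemann function of $\theta\in T_1\tM$ is $b_\theta(x)=\lim_{T\to\infty}(d(x,\gamma_\theta(T))-T)$. It is of class $C^1$ and
\begin{equation}\label{grad}
-\nabla b_\theta(x)=\lim_{T\to\infty}V(x,\gamma_\theta(T)).
\end{equation}
The integral curves of $-\nabla b_\theta$ are complete unit speed geodesics \cite{esch77}. The stable horospherical leaf of $\theta$ is
\[ \tilde{\mathcal F}^s(\theta)=\{-\nabla b_\theta(x): b_\theta(x)=0\}, \]
and the unstable leaf is $-\tilde{\mathcal F}^s(-\theta)$. The leaves in $T_1M$ are the projections of these sets. We do not assume that they form a foliation.

\subsection{Morse and contracting axes}\label{axes}
Every $a\in\Gamma\setminus\{1\}$ has an axis, that is, a geodesic $c$ with $a\,c(s)=c(s+\ell)$ for some $\ell>0$. Once an axis is fixed we put $o=c(0)$ and $|g|=d(o,go)$ for $g\in\Gamma$.

\begin{defi}
The element $a$ is \emph{Morse} if every quasi-geodesic with endpoints on $c$ stays within a distance of $c$ that depends only on its quasi-geodesic constants. The axis $c$ is \emph{contracting} if the nearest point projections to $c$ of all balls disjoint from $c$ have uniformly bounded diameter.
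\end{defi}

Being Morse depends only on the group. Contracting axes are Morse (Section 2 of \cite{act15}), and in a Gromov hyperbolic space every geodesic is contracting. We use two properties of a Morse axis.
\begin{enumerate}
\item[(M1)] For every $C\geq1$ there is $r_1$ such that any path from $c(s)$ to $c(s')$ of length at most $C|s-s'|$ comes within $r_1$ of the middle third of $c([s,s'])$. This is the middle recurrence property \cite{dms10,adt17}.
\item[(M2)] For every $r$ there is $r_2$ such that any geodesic segment with endpoints within $r$ of $c(s)$ and $c(s')$ is at Hausdorff distance at most $r_2$ from $c([s,s'])$. This is a standard consequence of the definition.
\end{enumerate}

\begin{lem}\label{indep}
Let $c$ be the axis of a Morse element $a$. There is $f\in\Gamma$ such that the geodesics
\[ c_1(s)=c(s),\quad c_2(s)=c(-s),\quad c_3(s)=fc(s),\quad c_4(s)=fc(-s) \]
satisfy $\sup_{s\geq0}d(c_i(s),c_j(s))=\infty$ for all $i\neq j$.
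\end{lem}
\begin{proof}
Suppose that $f$ fails. Then a half of $fc$ stays at bounded distance from $c$. As $\Gamma$ acts properly, $a^{-k}fa^j=a^{-k'}fa^{j'}$ for some integers with $j\neq j'$. So $fc$ is an axis of a non-trivial power of $a$, and it is at finite Hausdorff distance from $c$.

Apply (M1), with $C=2$, to long paths which leave $c$, run along $fc$ and return to $c$. We find points of $fc$ within $r_1$ of $c$ arbitrarily far out in both directions. By (M2), $fc$ lies within a distance $r_2$ of $c$ which does not depend on $f$.

If every $f$ failed, all of $\tM$ would lie within $r=r_2+d_0$ of $c$. The sphere of radius $t$ about $o$ would then be covered by $B(c(t),2r)$ and $B(c(-t),2r)$, and would meet both. For large $t$ this is impossible, since the sphere is connected.
\end{proof}

Now let $c$ be contracting, and let $\tau(x)$ be the least $s$ such that $c(s)$ is a nearest point of $c$ to $x$. Then $\tau(c(s))=s$ and $\tau(ax)=\tau(x)+\ell$. Contraction is equivalent to constriction (Section 2 of \cite{act15}): if $|\tau(x)-\tau(z)|$ is large, then $[x,z]$ passes uniformly close to $c(\tau(x))$ and $c(\tau(z))$. Together with (M2), this gives a constant $R\geq1$ such that
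\begin{equation}\label{C}
\tau(x)\leq s-R \ \text{ and }\ \tau(z)\geq s+R\quad\Longrightarrow\quad [x,z]\cap B(c(s),R)\neq\emptyset .
\end{equation}

\section{Divergence of almost every geodesic ray}
In this section there is no hypothesis on $\Gamma$.

\begin{defi}
The \emph{defect} of $\theta\in T_1\tM$ with respect to $z\in\tM$ is
\[ D(\theta,z)=1+d(\gamma_\theta(1),z)-d(\gamma_\theta(0),z)\geq0. \]
\end{defi}

By the triangle inequality,
\begin{equation}\label{lip}
|D(\theta,z)-D(\theta',z')|\leq d(\gamma_\theta(0),\gamma_{\theta'}(0))+d(\gamma_\theta(1),\gamma_{\theta'}(1))+2d(z,z').
\end{equation}

\begin{lem}\label{angle}
For every $\epsilon>0$ there is $\delta>0$ such that if $\theta\in S_x$, $z\neq x$ and $D(\theta,z)<\delta$, then $\sphericalangle(\theta,V(x,z))<\epsilon$.
\end{lem}
\begin{proof}
Let $\eta=V(x,z)$. The geodesic $\gamma_\eta$ is minimizing, so
\[ 1+d(x,z)=d(\gamma_\eta(-1),z)\leq d(\gamma_\eta(-1),\gamma_\theta(1))+d(\gamma_\theta(1),z). \]
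Thus $D(\theta,z)\geq2-d(\gamma_\eta(-1),\gamma_\theta(1))$, and Lemma \ref{corner} applies.
\end{proof}

For $r,\delta>0$ and an integer $N\geq1$, consider the closed $\Gamma$-invariant set
\[ E_N(r,\delta)=\{\theta\in T_1\tM: D(\theta,z)\geq\delta\text{ for some }z\in B(\gamma_\theta(N),r)\}. \]

\begin{lem}\label{count}
There is $C(r,\delta)<\infty$ such that every $\theta\in T_1\tM$ satisfies
\[ \#\{N\geq1:\phi_{-N}(\theta)\in E_N(r,\delta)\}\leq C(r,\delta). \]
\end{lem}
\begin{proof}
The point is that the ball attached to $\phi_{-N}(\theta)$ in the definition of $E_N$ is $B(\gamma_\theta(0),r)$ for every $N$. Let $Z$ be a $\delta/4$-dense subset of this ball. By compactness of $M$ we can bound $\#Z$ in terms of $r$ and $\delta$. If $\phi_{-N}(\theta)\in E_N(r,\delta)$, then by \eqref{lip} some $z\in Z$ has $D(\phi_{-N}(\theta),z)\geq\delta/2$. On the other hand, for each $z\in Z$ and each $m$,
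\[ \sum_{N=1}^mD(\phi_{-N}(\theta),z)=m+d(\gamma_\theta(0),z)-d(\gamma_\theta(-m),z)\leq2d(\gamma_\theta(0),z)\leq2r. \]
The terms are non-negative, so each $z$ accounts for at most $4r/\delta$ values of $N$.
\end{proof}

\begin{pro}\label{ae}
Let $\mu$ be a $\phi_t$-invariant probability measure on $T_1M$. For $\mu$-almost every vector, each of its lifts $\theta$ and every $r>0$,
\begin{equation}\label{good}
\lim_{t\to\infty}\ \sup\{D(\theta,z):z\in B(\gamma_\theta(t),r)\}=0.
\end{equation}
\end{pro}
\begin{proof}
Regard $E_N=E_N(r,\delta)$ as a subset of $T_1M$. By invariance of $\mu$ and Lemma \ref{count},
\[ \sum_{N\geq1}\mu(E_N)=\sum_{N\geq1}\mu(\phi_N(E_N))=\int\#\{N:\phi_{-N}(\theta)\in E_N\}\,d\mu(\theta)\leq C(r,\delta). \]
By the Borel-Cantelli Lemma, almost every vector belongs to finitely many $E_N$. Let $r$ and $1/\delta$ run over the positive integers. Since $B(\gamma_\theta(t),r)\subset B(\gamma_\theta(\lfloor t\rfloor),r+1)$, we get \eqref{good}.
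\end{proof}

\begin{proof}[Proof of Theorem \ref{green}]
Let $\theta\in S_x$ satisfy \eqref{good}, and fix $\epsilon,r>0$. By Lemma \ref{angle}, for large $t$ every $z\in B(\gamma_\theta(t),r)$ has $\sphericalangle(\theta,V(x,z))<\epsilon$. So no ray from $x$ making an angle at least $\epsilon$ with $\theta$ meets this ball.
\end{proof}

\section{Topological transitivity}
We first show that a Morse element allows us to join any two geodesic segments with a sublinear loss.

\begin{lem}\label{glue}
Suppose that $\Gamma$ has a Morse element, and let $0<\epsilon<1$. For all large $T$ and all $x,y\in B(o,2T)$ there is $g\in\Gamma$ with
\[ |g|\leq\epsilon T\quad\text{and}\quad d(x,gy)\geq d(x,o)+d(o,y)-\epsilon T. \]
\end{lem}
\begin{proof}
Take $f$ and $c_1,\dots,c_4$ from Lemma \ref{indep}. Choose a multiple $N$ of $\ell$ in $[\epsilon T/4,\epsilon T/2]$. Let $g_i$ be the power of $a$ or of $faf^{-1}$ with $g_ic_i(s)=c_i(s+N)$. Note that $|g_i|\leq N+2|f|$. The broken geodesic with vertices
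\[ c_i(0),\quad o,\quad x,\quad g_iy,\quad g_io,\quad c_i(N) \]
has length at most $8T+N+4|f|$, which is at most $40N/\epsilon$ for large $T$. By (M1) it comes within $r_1=r_1(\epsilon)$ of $c_i([N/3,2N/3])$. For large $T$ this does not happen on the first or the last side.

Say that a point $z$ \emph{follows} $c_i$ if $[o,z]$ comes within $r_1$ of $c_i([N/3,2N/3])$. If $z$ follows both $c_i$ and $c_j$, then by (M2) the distance $d(c_i(s),c_j(s))$ is bounded on $[0,N/3]$ by a constant independent of $T$. By Lemma \ref{indep}, for large $T$ each point follows at most one of the four geodesics.

We can therefore choose $i$ so that $x$ does not follow $c_i$ and $y$ does not follow the reverse of $c_i$. Then neither $[o,x]$ nor $[g_iy,g_io]$ comes within $r_1$ of the middle third, and so $[x,g_iy]$ does. Hence, for some $s\in[0,N]$,
\[ d(x,g_iy)\geq d(x,c_i(s))+d(c_i(s),g_iy)-2r_1\geq d(x,o)+d(o,y)-N-2|f|-2r_1. \]
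For large $T$, the element $g=g_i$ is as required.
\end{proof}

\begin{pro}\label{connect}
Suppose that $\Gamma$ has a Morse element. Let $\theta\in S_x$, $\eta\in S_y$ and $\delta>0$. There are $g\in\Gamma$ with $d(x,gy)$ arbitrarily large and
\[ D(\theta,gy)<\delta,\qquad D(g\eta,x)<\delta. \]
\end{pro}
\begin{proof}
Let $U$ be the set of $\theta'$ with $d(\gamma_{\theta'}(t),\gamma_\theta(t))<\delta/8$ for $t=0,1$. Define $U'$ in the same way for $\eta$. Birkhoff's Theorem for $\phi_1$ and the Liouville measure gives $\theta'\in U$ and $\eta'\in U'$ whose $\phi_1$-orbits visit $\Gamma U$ and $\Gamma U'$, respectively, with positive frequency. So there is $\beta>0$ such that, for all large integers $T$, at least $\beta T^2$ pairs of integers $0\leq i,j<T/2$ satisfy
\begin{equation}\label{ret}
\phi_i(\theta')\in\Gamma U\quad\text{and}\quad\phi_j(\eta')\in\Gamma U'.
\end{equation}
Fix $\epsilon<\min(1/6,\beta\delta/12)$.

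Move $\gamma_{\theta'}$ and $\gamma_{\eta'}$ by elements of $\Gamma$ so that their points at time $T$ lie within $d_0$ of $o$. Apply Lemma \ref{glue} to their points at time $0$, and move the second geodesic by the resulting element. We obtain translates $\sigma$ of $\gamma_{\theta'}$ and $\sigma'$ of $\gamma_{\eta'}$ with
\[ d(\sigma(0),\sigma'(0))\geq2T-2d_0-\epsilon T,\qquad d(\sigma(T),\sigma'(T))\leq\epsilon T+2d_0. \]

Consider $F(i,j)=d(\sigma(i),\sigma'(j))+i+j$ on $\{0,\dots,T\}^2$. Its increments are defects:
\[ F(i+1,j)-F(i,j)=D(\dot\sigma(i),\sigma'(j)),\qquad F(i,j+1)-F(i,j)=D(\dot\sigma'(j),\sigma(i)). \]
Thus $F$ is non-decreasing in each variable. For large $T$ we have $F(T,T)-F(0,0)\leq3\epsilon T$. So each row and each column contains at most $6\epsilon T/\delta$ increments of size $\geq\delta/2$. In total, at most $12\epsilon T^2/\delta<\beta T^2$ pairs $i,j<T$ have such an increment.

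Hence some pair satisfying \eqref{ret} has both increments smaller than $\delta/2$. Write $\dot\sigma(i)\in g_1U$ and $\dot\sigma'(j)\in g_2U'$. By \eqref{lip}, $D(g_1\theta,g_2y)<\delta$ and $D(g_2\eta,g_1x)<\delta$. Moreover $d(\sigma(i),\sigma'(j))\geq F(0,0)-T\geq T/2$ for large $T$. Take $g=g_1^{-1}g_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
Apply Proposition \ref{connect} to $\theta$ and $-\eta$ with $\delta$ small. By Lemma \ref{angle}, the segment $[x,gy]$ starts with a vector close to $\theta$ and ends with a vector close to $g\eta$. So any two non-empty open subsets of $T_1M$ are joined by an orbit. Baire's Theorem gives a dense orbit.
\end{proof}

\subsection{Manifolds of dimension three}
The next obstruction holds in every dimension.

\begin{lem}\label{seifert}
If $\Gamma$ has an infinite cyclic normal subgroup, then $\phi_t$ is not topologically transitive.
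\end{lem}
\begin{proof}
Let $a$ generate the subgroup and $c$ be an axis of $a$. Choose $\eta\in S_o$ not tangent to $c$. Since $a^{\pm1}o=c(\pm\ell)$, there is $\kappa>0$ with
\[ d(a^{\pm1}o,\gamma_\eta(1))\leq\ell+1-\kappa\quad\text{for both signs}. \]

Suppose there is a dense orbit. Then its $\alpha$-limit set or its $\omega$-limit set is all of $T_1M$. So there are geodesics $\sigma$, times $s\geq\ell$ and elements $g\in\Gamma$ such that $\dot\sigma(0)$ is arbitrarily close to $\dot c(0)$ and $g^{-1}\dot\sigma(s)$ is arbitrarily close to $\eta$. Comparing $\sigma$ with a path that runs along $a^{-1}\sigma$, we get
\[ s+1=d(\sigma(0),\sigma(s+1))\leq d(\sigma(0),a^{-1}\sigma(\ell))+(s-\ell)+d(a^{-1}\sigma(s),\sigma(s+1)). \]
The first term on the right is arbitrarily small. Since $g^{-1}a^{-1}g=a^{\pm1}$, the last term exceeds $\ell+1-\kappa$ by an arbitrarily small amount at most. This is a contradiction.
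\end{proof}

\begin{proof}[Proof of Corollary \ref{three}]
As $\tM$ is diffeomorphic to $\mathbb R^3$, $M$ is irreducible and $\Gamma$ is infinite. If $M$ is Seifert fibered, a regular fiber generates an infinite cyclic normal subgroup, and Lemma \ref{seifert} applies.

Otherwise $\Gamma$ is acylindrically hyperbolic or virtually polycyclic \cite{mino15}. Solvable subgroups of $\Gamma$ are virtually abelian \cite{croke86,ivanov14}. So in the second case $M$ would carry a flat metric and be Seifert fibered \cite{afw15}. Thus $\Gamma$ is acylindrically hyperbolic. It has a Morse element \cite{sisto16}, and Theorem \ref{main}(1) applies.
\end{proof}

\section{Gates of a contracting axis}
From now on $c$ is a contracting axis of $a$, with $\tau$ and $R$ as in \eqref{C}.

\begin{lem}\label{tau}
For all $x,z\in\tM$ we have $|\tau(x)-\tau(z)|\leq d(x,z)+4R$. Every $p\in[x,z]$ satisfies
\[ \min(\tau(x),\tau(z))-7R\leq\tau(p)\leq\max(\tau(x),\tau(z))+7R. \]
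\end{lem}
\begin{proof}
If $\tau(z)-\tau(x)\geq2R$, then $[x,z]$ passes within $R$ of both $c(\tau(x)+R)$ and $c(\tau(z)-R)$. This gives the first inequality.

Put $s=\max(\tau(x),\tau(z))+R$ and suppose that $\tau(p)\geq s+R$. Then $[x,p]$ and $[p,z]$ both meet $B(c(s),R)$. Hence $d(p,c(s))\leq2R$ and $\tau(p)\leq s+6R$. The lower bound is symmetric.
\end{proof}

We set
\[ B_0=B(o,R),\qquad A^+=\{\tau\geq R\}\cup B_0,\qquad A^-=\{\tau\leq-R\}\cup B_0. \]
For $h\in\Gamma$, we call $(hA^-,hB_0,hA^+)$ the \emph{gate} of $h$. By \eqref{C}, every segment from $hA^-$ to $hA^+$ meets $hB_0$. In particular,
\begin{equation}\label{min}
d(x,z)=\min_{y\in B_0}\big(d(x,y)+d(y,z)\big)\qquad\text{for }x\in A^-,\ z\in A^+.
\end{equation}
Lemma \ref{tau} shows that $\tau\geq-5R$ on $A^+$, and therefore
\begin{equation}\label{far}
\tau(h^{-1}x)\leq-K\quad\Longrightarrow\quad d(x,hA^+)\geq K-9R.
\end{equation}
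Replacing $c(s),a,\tau$ by $c(-s),a^{-1},-\tau$ preserves \eqref{C} and exchanges $A^+$ with $A^-$. So each statement below has a \emph{reversed} version, with the same proof.

\begin{lem}\label{place}
For every $K>0$ there is $R_K$ such that, for all $x,p\in\tM$, some $h\in\Gamma$ satisfies $d(ho,p)\leq R_K$ and $\tau(h^{-1}x)\leq-K$.
\end{lem}
\begin{proof}
Take $f$ from Lemma \ref{indep}. Choose $s\geq R+|\tau(f^{-1}o)|$ with $d(c(s),fc(s))>4R+|f|$. If $\tau(z)$ and $\tau(f^{-1}z)$ were both at least $s+R$, then $[o,z]$ would pass within $R$ of $c(s)$ and of $fc(s)$. This would force $d(c(s),fc(s))\leq4R+|f|$. Hence every $z$ satisfies $\min(\tau(z),\tau(f^{-1}z))<s+R$.

Choose $h_0\in\Gamma$ with $d(h_0o,p)\leq d_0$, and an integer $m$ with $m\ell\geq K+s+R$. Taking $z=h_0^{-1}x$, we see that $h=h_0a^m$ or $h=h_0fa^m$ works, with $R_K=d_0+|f|+m\ell$.
\end{proof}

The first item of the next lemma is where Theorem \ref{green} enters. It replaces the visibility axiom.

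\begin{lem}\label{aim}
Let $x\in\tM$.
\begin{enumerate}
\item For every non-empty open $O\subset S_x$ and every $K\geq10R$ there is $h\in\Gamma$ with $\tau(h^{-1}x)\leq-K$ and $V(x,hA^+)\subset O$.
\item If $\tau(h^{-1}x)\leq0$, there are $r>0$ and a non-empty open $O'\subset S_x$ such that $\gamma_\theta(t)\in hA^+$ for all $\theta\in O'$ and $t\geq r$.
\end{enumerate}
\end{lem}
\begin{proof}
For item 1, fix $\theta\in O$. By Lemma \ref{angle} there is $\delta>0$ such that $V(x,z)\in O$ whenever $z\neq x$ and $D(\theta,z)<\delta$. Proposition \ref{ae} for the Liouville measure shows that the vectors satisfying \eqref{good} are dense. Choose such a vector $\theta'$ so close to $\theta$ that $|D(\theta,\cdot)-D(\theta',\cdot)|<\delta/2$, using \eqref{lip}.

For large $t$, the ball $B(\gamma_{\theta'}(t),R_K+R)$ misses $x$, and all its points $p$ satisfy $V(x,p)\in O$. Lemma \ref{place} gives $h$ with $\tau(h^{-1}x)\leq-K$ and $hB_0$ inside this ball. Since $x\in hA^-$, each segment from $x$ to $hA^+$ meets $hB_0$. So it starts in $O$.

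For item 2, let $q=hc(20R)$, $r=d(x,q)$ and $O'=\{\theta\in S_x:d(\gamma_\theta(r),q)<1\}$. For $\theta\in O'$, Lemma \ref{tau} gives $\tau(h^{-1}\gamma_\theta(r))\geq15R$. The same lemma then gives $\tau(h^{-1}\gamma_\theta(t))\geq8R$ for $t\geq r$.
\end{proof}

We now find gates beyond which all points have almost the same distance function, up to a constant, on a given ball.

\begin{lem}\label{pinch}
Let $x\in\tM$, $O\subset S_x$ be a non-empty open set, $K\geq10R$ and $\rho,\epsilon>0$. There is $h\in\Gamma$ with $\tau(h^{-1}x)\leq-K$, $V(x,hA^+)\subset O$ and
\[ d(y,z)-d(x,z)=d(y,z')-d(x,z')\pm\epsilon\qquad\text{for all }y\in B(x,\rho),\ z,z'\in hA^+. \]
\end{lem}
\begin{proof}
Choose $0<\sigma\leq1/2$ with $(1+2C_0)\sigma\rho\leq\epsilon/2$, and a finite $\epsilon/4$-dense subset $Y$ of $B(x,\rho)$. Divide the segments from $x$ to the points of $Y$ into pieces of length at most $\sigma$. Let $x_1,\dots,x_m$ be all the endpoints of the pieces.

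We construct $h_0,\dots,h_m\in\Gamma$ such that $\tau(h_i^{-1}y)\leq-K$ for all $y\in B(x,\rho)$, $V(x,h_0A^+)\subset O$, and for $i\geq1$
\[ h_iA^+\subset h_{i-1}A^+,\qquad \operatorname{diam}V(x_i,h_iA^+)\leq\sigma. \]
Lemma \ref{aim}(1), with the constant $K+\rho+4R$, gives $h_0$. Given $h_{i-1}$, apply Lemma \ref{aim}(2) at $x_i$ to get $O'$ and $r$. Shrink $O'$ to have diameter at most $\sigma$. Then apply Lemma \ref{aim}(1) at $x_i$, with the set $O'$ and the constant $K+2\rho+r+9R$, to get $h_i$. By \eqref{far}, the points of $h_iA^+$ are at distance at least $r$ from $x_i$. They lie in directions of $O'$, so they belong to $h_{i-1}A^+$. The bound for $\tau$ on $B(x,\rho)$ follows from Lemma \ref{tau}.

Put $h=h_m$. For $z,z'\in hA^+$, let $u=d(\cdot,z)-d(\cdot,z')$. By \eqref{far} and Lemma \ref{taylor}, $u$ changes by at most $(1+2C_0)\sigma\lambda$ between the endpoints of a piece of length $\lambda$. Hence $|u(y)-u(x)|\leq\epsilon/2$ for $y\in Y$. As $u$ is $2$-Lipschitz, the lemma follows.
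\end{proof}

\begin{proof}[Proof of Corollary \ref{generic}]
Here every axis is contracting. For $x\in\tM$, the endpoint map $e_x:S_x\to\partial\tM$ is continuous and onto. So the set
\[ G(x,\epsilon)=\{\xi\in\partial\tM:\operatorname{diam}e_x^{-1}(\xi)<\epsilon\} \]
is open. Given a non-empty open $U\subset\partial\tM$, choose a non-empty open $O\subset e_x^{-1}(U)$ of diameter less than $\epsilon$, and take $h$ from Lemma \ref{aim}(1). By Lemma \ref{tau}, every ray from $x$ to $\xi=hc(+\infty)$ enters $hA^+$, and so it starts in $O$. Thus $\xi\in U\cap G(x,\epsilon)$, and $G(x,\epsilon)$ is dense.

Let $G$ be the intersection of the sets $G(x_i,1/k)$, where $k\geq1$ and $(x_i)$ is a dense sequence in $\tM$. Suppose that the rays of $\theta,\eta\in S_y$ end at the same point $\xi\in G$. By \eqref{grad} and hyperbolicity, the rays of $-\nabla b_\theta(x_i)$ and $-\nabla b_\eta(x_i)$ also end at $\xi$, so these vectors agree. By continuity $\nabla b_\theta=\nabla b_\eta$ everywhere. Evaluating at $y$ gives $\theta=\eta$.
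\end{proof}

\section{Lengths of geodesic arcs}
Consider the semigroup
\[ \mathcal S=\{g\in\Gamma: gA^+\subset A^+\text{ and }g^{-1}A^-\subset A^-\}, \]
which contains the identity. The goal of this section is the following statement.

\begin{pro}\label{lengths}
For every $\epsilon>0$ there is $C>0$ with the following property. If $x\in A^-$, $z\in A^+$ and $t\geq d(x,o)+d(o,z)+C$, then $d(x,wz)=t\pm\epsilon$ for some $w\in\mathcal S$.
\end{pro}

Let $O_0$ be the open set of $\theta\in S_o$ with $d(\gamma_\theta(s),c(s))<1$ for $s=\pm40R$.

\begin{lem}\label{semi}
The semigroup $\mathcal S$ has the following properties.
\begin{enumerate}
\item If $\tau(go)\geq20R$ and $\tau(g^{-1}o)\leq-20R$, then $g\in\mathcal S$.
\item If $\tau(h^{-1}o)\leq-50R$ and $V(o,hA^+)\subset O_0$, then $h\in\mathcal S$. If $\tau(h^{-1}o)\geq50R$ and $V(o,hA^-)\subset-O_0$, then $h^{-1}\in\mathcal S$.
\item For $x\in A^-$, $z\in A^+$ and $w\in\mathcal S$,
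\[ 0\leq d(x,o)+|w|+d(o,z)-d(x,wz)\leq4R. \]
\end{enumerate}
\end{lem}
\begin{proof}
For item 1, let $z\in gA^+$. Since $o\in gA^-$, the segment $[o,z]$ meets $gB_0$, where $\tau\geq15R$. By Lemma \ref{tau}, $\tau(z)\geq8R$, so $z\in A^+$. The inclusion $g^{-1}A^-\subset A^-$ is the reversed statement.

For item 2, \eqref{far} gives $|h|\geq41R$. So $[o,ho]$ passes within $1$ of $c(40R)$, and Lemma \ref{tau} gives $\tau(ho)\geq28R$. Now item 1 applies. The second assertion is the reversed one.

For item 3, the segments $[x,wz]$ and $[w^{-1}o,z]$ both meet $B_0$. Hence $d(x,wz)\geq d(x,o)+d(o,wz)-2R$ and $d(o,wz)\geq|w|+d(o,z)-2R$. The other inequality is the triangle inequality.
\end{proof}

\begin{lem}\label{add}
For every $\epsilon>0$ there is $p\in\mathcal S$ such that $\tau(p^{-1}o)\leq0$, $V(o,pA^+)\subset O_0$ and
\begin{equation}\label{P}
d(x,pz)=d(x,po)+d(o,pz)-|p|\pm\epsilon\qquad\text{for all }x\in A^-,\ z\in A^+.
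\end{equation}
\end{lem}
\begin{proof}
Let $p$ be given by Lemma \ref{pinch} at the point $o$, with $O=O_0$, $K=50R$ and $\rho=R$. By Lemma \ref{semi}(2), $p\in\mathcal S$, so $pz$ and $po$ lie in $A^+$. For all $y\in B_0$ we have $d(y,pz)-d(o,pz)=d(y,po)-|p|\pm\epsilon$. Add $d(x,y)$ to both sides, minimize over $y$ and use \eqref{min}.
\end{proof}

The cross ratio of four points of $\tM$ is
\[ [x_0,x_1;z_0,z_1]=d(x_0,z_0)+d(x_1,z_1)-d(x_0,z_1)-d(x_1,z_0). \]
We next find four gates on which it is small but bounded away from zero.

\begin{lem}\label{cross}
For every $\epsilon>0$ there are $\kappa>0$ and $s_0,s_1,t_0,t_1\in\mathcal S$ such that
\[ \kappa\leq[x_0,x_1;z_0,z_1]\leq\epsilon\qquad\text{whenever }x_i\in s_i^{-1}A^-\text{ and }z_i\in t_iA^+\text{ for }i=0,1. \]
\end{lem}
\begin{proof}
Take $p$ from Lemma \ref{add} with error $\epsilon/4$. By \eqref{P}, the cross ratio is at most $\epsilon$ whenever $x_0,x_1\in A^-$ and $z_0,z_1\in pA^+$. Lemma \ref{aim}(2) gives $r>0$ and a non-empty open $O'\subset S_o$ whose rays lie in $pA^+$ from time $r$ on. Necessarily $O'\subset O_0$.

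As $n\geq2$, there are non-empty open sets $U_0,U_1\subset O'$ with disjoint closures. Define the excess
\[ e(x,z)=d(x,o)+d(o,z)-d(x,z). \]
By Lemma \ref{corner} there is $\kappa>0$ such that
\begin{equation}\label{big}
e(x,z)\geq\kappa\quad\text{if }d(o,x),d(o,z)\geq1,\ -V(o,x)\in U_i,\ V(o,z)\in U_{1-i}.
\end{equation}

Fix $i\in\{0,1\}$. Apply Lemma \ref{pinch} at $o$ with the set $U_i$, $K=50R+r$, $\rho=R$ and error $\kappa/4$. Call the resulting element $t_i$. Then $t_i\in\mathcal S$ by Lemma \ref{semi}(2), and $t_iA^+\subset pA^+$ by \eqref{far}. Lemma \ref{aim}(2) gives a non-empty open $U_i'\subset S_o$ whose rays eventually lie in $t_iA^+$. Necessarily $U_i'\subset U_i$. Now apply the reversed version of Lemma \ref{pinch} at $o$, with the set $-U_i'$ and the same constants. Call the resulting element $s_i^{-1}$. Then $V(o,s_i^{-1}A^-)\subset-U_i'$, and $s_i\in\mathcal S$ by Lemma \ref{semi}(2).

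Let $x^*=s_i^{-1}o$. The continuation of $[x^*,o]$ beyond $o$ has direction in $U_i'$, so it contains a point $z^*\in t_iA^+$. Clearly $e(x^*,z^*)=0$. For $x\in s_i^{-1}A^-$ and $z\in t_iA^+$, Equation \eqref{min} gives
\[ e(x,z)=-\min_{y\in B_0}\Big(\big(d(y,x)-d(o,x)\big)+\big(d(y,z)-d(o,z)\big)\Big). \]
Each of the two inner brackets changes by at most $\kappa/4$ when $(x,z)$ is replaced by $(x^*,z^*)$. Hence $e(x,z)\leq\kappa/2$. Together with \eqref{big}, this yields
\[ [x_0,x_1;z_0,z_1]=e(x_0,z_1)+e(x_1,z_0)-e(x_0,z_0)-e(x_1,z_1)\geq\kappa. \]
The upper bound holds because $s_i^{-1}A^-\subset A^-$ and $t_iA^+\subset pA^+$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lengths}]
Take $\kappa,s_i,t_i$ from Lemma \ref{cross} applied with $\epsilon/2$, so that $\kappa\leq\epsilon/2$. Then take $p$ from Lemma \ref{add} with error $\kappa/12$. For $g,g'\in\mathcal S$, $x\in A^-$ and $z\in A^+$, three applications of \eqref{P} give
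\begin{align*}
d(x,pgpg'pz)&=d(x,po)+d(o,pgpg'pz)-|p|\pm\kappa/12,\\
d(o,pgpg'pz)&=|pgp|+d(o,pg'pz)-|p|\pm\kappa/12,\\
d(o,pg'pz)&=|pg'p|+d(o,pz)-|p|\pm\kappa/12.
\end{align*}
In the second and third lines, \eqref{P} is applied with $(pg)^{-1}o$ and $(pg')^{-1}o$ in the role of $x$.

Consider the two elements of $\mathcal S$
\[ u=p\,s_0t_0\,p\,s_1t_1\,p,\qquad v=p\,s_0t_1\,p\,s_1t_0\,p. \]
We have $|ps_it_jp|=d(x_i,z_j)$, where $x_i=s_i^{-1}p^{-1}o\in s_i^{-1}A^-$ and $z_j=t_jpo\in t_jA^+$. Therefore $d(x,uz)-d(x,vz)=[x_0,x_1;z_0,z_1]\pm\kappa/2$, and so
\begin{equation}\label{step}
\kappa/2\leq d(x,uz)-d(x,vz)\leq\epsilon\qquad\text{for all }x\in A^-,\ z\in A^+.
\end{equation}

By Lemma \ref{semi}(1), some positive power $b$ of $a$ lies in $\mathcal S$. Put $L=|b|+4R$ and fix an integer $k\geq2L/\kappa$. Given $x\in A^-$ and $z\in A^+$, define
\[ \lambda(j,m)=d(x,u^jv^{k-j}b^mz),\qquad 0\leq j\leq k,\ m\geq0. \]
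Applying \eqref{step} to $u^{-j}x\in A^-$ and $v^{k-j-1}b^mz\in A^+$, we get
\[ \kappa/2\leq\lambda(j+1,m)-\lambda(j,m)\leq\epsilon. \]
In particular $\lambda(k,m)\geq\lambda(0,m)+L$. Now apply Lemma \ref{semi}(3) to $v^{-k}x$, $z$ and $w=b^m$. Since $|b^m|=m|b|$, it shows that $\lambda(0,m)\to\infty$ and $\lambda(0,m+1)\leq\lambda(0,m)+L$.

Thus every $t\geq\lambda(0,0)$ lies between $\lambda(0,m)$ and $\lambda(k,m)$ for some $m$. It is then within $\epsilon$ of some $\lambda(j,m)$. As $\lambda(0,0)\leq d(x,o)+|v^k|+d(o,z)$, the proposition holds with $C=|v^k|$.
\end{proof}

\section{Topological mixing and density of the horospherical leaves}
The two propositions of this section prove Theorem \ref{main}(2). The first one is stronger than mixing, since the base points of the arcs are prescribed.

\begin{pro}\label{mix}
Let $M$ be a compact manifold without conjugate points whose universal covering has a contracting axis. Let $O\subset S_x$ and $O'\subset S_y$ be non-empty open sets and $\epsilon>0$. For every large $t$ there is $g\in\Gamma$ such that $[x,gy]$ has length $t\pm\epsilon$, initial vector in $O$ and final vector in $gO'$. In particular, $\phi_t$ is topologically mixing.
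\end{pro}
\begin{proof}
Lemma \ref{aim}(1) and its reversed version give $h,k\in\Gamma$ with
\[ h^{-1}x\in A^-,\quad V(x,hA^+)\subset O,\qquad k^{-1}y\in A^+,\quad V(y,kA^-)\subset-O'. \]
For $w\in\mathcal S$ put $g=hwk^{-1}$. Then $gy\in hA^+$ and $g^{-1}x\in kA^-$. So $[x,gy]$ starts in $O$ and ends in $gO'$. Its length is $d(h^{-1}x,wk^{-1}y)$. By Proposition \ref{lengths}, for every large $t$ we can choose $w$ so that this length is $t\pm\epsilon$.

Given non-empty open sets $U,U'\subset T_1M$, choose $O$, $O'$ and $\epsilon$ so that $O$ projects into $U$ and $\phi_s(O')$ projects into $U'$ for all $|s|\leq\epsilon$. Then $\phi_t(U)\cap U'\neq\emptyset$ for all large $t$. Exchanging $U$ and $U'$ gives the negative times.
\end{proof}

\begin{pro}\label{horo}
Let $M$ be a compact manifold without conjugate points whose universal covering has a contracting axis. Then every stable and every unstable horospherical leaf is dense in $T_1M$.
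\end{pro}
\begin{proof}
It is enough to treat $\tilde{\mathcal F}^s(\theta)$ for $\theta\in T_1\tM$. Fix a non-empty open $O\subset S_x$ and $\epsilon>0$. Lemma \ref{aim}(1) gives $h$ with $x'=h^{-1}x\in A^-$ and $V(x,hA^+)\subset O$. Let $C$ be given by Proposition \ref{lengths}, and let $R'$ be the constant of the reversed version of Lemma \ref{place} for $K=R$. Put $r=d(x',o)+R'+C$ and $z_T=\gamma_\theta(T)$.

For each $T\geq r$ there is $k\in\Gamma$ with $d(ko,\gamma_\theta(r))\leq R'$ and $k^{-1}z_T\in A^+$. Only finitely many $k$ can occur, so a single $k$ works along a sequence $T\to\infty$. We have $d(o,k^{-1}z_T)=T-r\pm R'$, and hence
\[ T\geq d(x',o)+d(o,k^{-1}z_T)+C. \]
Proposition \ref{lengths} gives $w_T\in\mathcal S$ with $d(x',w_Tk^{-1}z_T)=T\pm\epsilon$. By Lemma \ref{semi}(3), $|w_T|\leq r+R'+4R+\epsilon$. Passing to a subsequence, we may assume that $w_T=w$ is constant.

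Let $g=kw^{-1}h^{-1}$. Then $g^{-1}z_T\in hA^+$, and so
\[ V(gx,z_T)\in gO\qquad\text{and}\qquad d(gx,z_T)=T\pm\epsilon. \]
Letting $T\to\infty$ and using \eqref{grad}, we find that $\eta=-\nabla b_\theta(gx)$ lies in the closure of $gO$, and that $s=b_\theta(gx)$ satisfies $|s|\leq\epsilon$. The vector $\phi_s(\eta)$ belongs to $\tilde{\mathcal F}^s(\theta)$. Since $x$, $O$ and $\epsilon$ are arbitrary, the projection of the leaf is dense.
\end{proof}

We close with what these arguments do not prove. Theorem \ref{green} leaves an exceptional set, null for every invariant measure, so it does not show that \emph{all} geodesic rays diverge. For a Morse axis which is not contracting we obtain transitivity but not mixing. Finally, we control a connecting geodesic near its two ends only, and in between it may follow any geodesic of a strip. For this reason we do not prove the density of closed geodesics, nor the density of the expansive set asked for in \cite{mam23}.

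\begin{thebibliography}{99}
\bibitem{adt17} T. Aougab, M. G. Durham and S. J. Taylor. Pulling back stability with applications to $\mathrm{Out}(F_n)$ and relatively hyperbolic groups. \emph{J. London Math. Soc.} 96 (2017).
\bibitem{act15} G. N. Arzhantseva, C. H. Cashen and J. Tao. Growth tight actions. \emph{Pacific J. Math.} 278 (2015).
\bibitem{afw15} M. Aschenbrenner, S. Friedl and H. Wilton. \emph{3-manifold groups}. European Mathematical Society, 2015.
\bibitem{ball82} W. Ballmann. Axial isometries of manifolds of non-positive curvature. \emph{Math. Ann.} 259 (1982).
\bibitem{best09} M. Bestvina and K. Fujiwara. A characterization of higher rank symmetric spaces via bounded cohomology. \emph{Geom. Funct. Anal.} 19 (2009).
\bibitem{burns21} K. Burns and V. S. Matveev. Open problems and questions about geodesics. \emph{Ergodic Theory Dynam. Systems} 41 (2021).
\bibitem{clim21} V. Climenhaga, G. Knieper and K. War. Uniqueness of the measure of maximal entropy for geodesic flows on certain manifolds without conjugate points. \emph{Adv. Math.} 376 (2021).
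\bibitem{croke86} C. B. Croke and V. Schroeder. The fundamental group of compact manifolds without conjugate points. \emph{Comment. Math. Helv.} 61 (1986).
\bibitem{dalbo00} F. Dal'Bo. Topologie du feuilletage fortement stable. \emph{Ann. Inst. Fourier} 50 (2000).
\bibitem{dms10} C. Dru\c{t}u, S. Mozes and M. Sapir. Divergence in lattices in semisimple Lie groups and graphs of groups. \emph{Trans. Amer. Math. Soc.} 362 (2010).
\bibitem{eber72} P. Eberlein. Geodesic flow in certain manifolds without conjugate points. \emph{Trans. Amer. Math. Soc.} 167 (1972).
\bibitem{eber73} P. Eberlein. Geodesic flows on negatively curved manifolds II. \emph{Trans. Amer. Math. Soc.} 178 (1973).
\bibitem{esch77} J.-H. Eschenburg. Horospheres and the stable part of the geodesic flow. \emph{Math. Z.} 153 (1977).
\bibitem{green54} L. W. Green. Surfaces without conjugate points. \emph{Trans. Amer. Math. Soc.} 76 (1954).
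\bibitem{ivanov14} S. Ivanov and V. Kapovitch. Manifolds without conjugate points and their fundamental groups. \emph{J. Differential Geom.} 96 (2014).
\bibitem{knie25} G. Knieper. Uniqueness of the measure of maximal entropy for geodesic flows on coarse hyperbolic manifolds without conjugate points. arXiv:2511.03672.
\bibitem{mam23} E. F. Mamani. Geodesic flows of compact higher genus surfaces without conjugate points have expansive factors. arXiv:2309.08091.
\bibitem{mamrug23} E. F. Mamani and R. Ruggiero. Expansive factors for geodesic flows of compact manifolds without conjugate points and with visibility universal covering. arXiv:2311.02698.
\bibitem{mather91} J. N. Mather. Action minimizing invariant measures for positive definite Lagrangian systems. \emph{Math. Z.} 207 (1991).
\bibitem{mino15} A. Minasyan and D. Osin. Acylindrical hyperbolicity of groups acting on trees. \emph{Math. Ann.} 362 (2015).
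\bibitem{morse24} H. M. Morse. A fundamental class of geodesics on any closed surface of genus greater than one. \emph{Trans. Amer. Math. Soc.} 26 (1924).
\bibitem{osin06} D. Osin. Elementary subgroups of relatively hyperbolic groups and bounded generation. \emph{Internat. J. Algebra Comput.} 16 (2006).
\bibitem{otal92} J.-P. Otal. Sur la g\'eom\'etrie symplectique de l'espace des g\'eod\'esiques d'une vari\'et\'e \`a courbure n\'egative. \emph{Rev. Mat. Iberoamericana} 8 (1992).
\bibitem{rugg08} R. Ruggiero. A note on the divergence of geodesic rays in manifolds without conjugate points. \emph{Geom. Dedicata} 134 (2008).
\bibitem{sisto13} A. Sisto. Projections and relative hyperbolicity. \emph{Enseign. Math.} 59 (2013).
\bibitem{sisto16} A. Sisto. Quasi-convexity of hyperbolically embedded subgroups. \emph{Math. Z.} 283 (2016).
\bibitem{wu24} W. Wu. On ergodic properties of geodesic flows on uniform visibility manifolds without conjugate points. arXiv:2405.11635.
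\bibitem{yang19} W. Yang. Statistically convex-cocompact actions of groups with contracting elements. \emph{Int. Math. Res. Not.} (2019).
\end{thebibliography}

\end{document}
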